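# An Approximation Scheme for Preemptive Stochastic Scheduling

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the duration of a job is known only through its distribution, a scheduler can run the job for a while, observe whether it completes, and then reconsider. We study this setting on identical machines with release dates, where the objective is the expected weighted sum of completion times. To our knowledge, the best approximation ratio has been 2 since the work of Megow and Vredeveld in 2006. Our main result settles the approximability of the problem: for arbitrary independent distributions with finite support and any number of machines, there is a deterministic $(1+\varepsilon)$-approximate policy with running time $f(\varepsilon)$ times a polynomial in the input size. For jobs that are released together, we also show that the Gittins index policy has ratio at most $4/3$. Both analyses resemble an amortization argument from scheduling with obligatory tests.

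## 1 Introduction

Computations and repair tasks often have unknown durations, although past data show how these durations are distributed. If jobs can be interrupted, running a job both advances it and yields information about it. On one machine without release dates, the Gittins index policy balances these effects optimally [16, 20]. With release dates or several machines, the problem is NP-hard even for deterministic jobs.

Megow and Vredeveld [11] showed that an index policy is 2-approximate for the general problem $P\mid r_j,\mathrm{pmtn}\mid \mathbb E[\sum w_jC_j]$, and that this is tight for their policy. We know of no better ratio for arbitrary distributions, even on one machine with release dates. The deterministic problem, in contrast, has an approximation scheme [1]. That scheme classifies jobs by their sizes. In our setting the sizes are unknown, and an optimal policy may react differently to exponentially many histories. Our aim is to close this gap.

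Our charging arguments resemble the analysis of 1-SORT by Dogeas, Erlebach and Liang [5]. They place the delays of a schedule on the vertices and edges of a complete graph on the jobs. Some terms compare badly with their counterparts in the optimum, but their presence forces other terms to exist that can absorb the loss. We work in a different model, with a different grouping of the terms.

### 1.1 Our contributions

For arbitrary release dates, we give an efficient polynomial-time approximation scheme (Theorem 4). The number of machines is part of the input, and no bound on the variances is needed. The scheme cuts time into phases. A single phase may cost much more than the corresponding part of the optimum, but we charge the excess to the vertices and edges of the jobs that survive a short probing step. It then suffices to solve each phase with an *additive* error. A fully polynomial scheme does not exist unless P = NP.

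For uniform release dates, we improve the guarantee of the Gittins index policy from 2 to $4/3$ (Theorem 9). Here the delay that early work causes for late work is charged to the delays within these two groups.

### 1.2 Related Work

Weiss [20] proved additive guarantees for the Gittins index policy on parallel machines. For non-preemptive stochastic scheduling, the classical ratios depend on the coefficients of variation [12, 18]. In that model, Jäger and Skutella [6] obtained ratio $4/3$ for exponential distributions, and Antoniadis et al. [2] gave an approximation scheme for Bernoulli jobs with a bounded number of sizes. The testing model of [5] has since been studied by Rozhoň [14] and Buld [4].

We use several established techniques. Pairwise delays and geometric service levels appear in the work of Motwani et al. [13]. Restarting a schedule at widely spaced times follows Sitters' scheme for deterministic latency problems [17]. Imposing capacity constraints only in expectation goes back to Whittle [21]; see also [18]. Our charges are Weber's prevailing charges [19], and integrating remaining work over index thresholds follows Scully et al. [15]. Our bounded-horizon subproblem resembles stochastic knapsack with extra capacity [3, 9], but has parallel machines, release dates and resumable jobs.

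### 1.3 Outline of the paper

Section 2 introduces the model and basic tools. Section 3 contains the approximation scheme, and Section 4 treats the Gittins index policy. Section 5 lists open questions.

## 2 Problem Definition and Preliminaries

**Problem definition.** There are $n$ jobs and $m$ identical machines. Job $j$ has a weight $w_j>0$, a release date $r_j\ge0$ and a random processing time $P_j>0$. The $P_j$ are independent. Their distributions have finite support and are given explicitly, and all data are rational. We write
$$F_j(y)=\Pr[P_j\le y],\qquad A_j(y)=\mathbb E\min\{P_j,y\}=\int_0^y(1-F_j(x))\,dx .$$

At any time, a *policy* runs at most $m$ released jobs, each on one machine. Preemption and migration are free. Decisions may depend on the instance, on random bits, and on the completions observed so far. Job $j$ completes at the time $C_j$ when its *service* $x_j(t)$ reaches $P_j$.

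Let $y_j(t)$ be the service that $j$ would have at time $t$ if $P_j$ were replaced by its largest possible value. The two runs agree until $j$ completes. Hence
$$y_j\text{ is independent of }P_j,\qquad x_j(t)=\min\{P_j,y_j(t)\},\qquad C_j\le t\iff P_j\le y_j(t).\tag{1}$$

**The objective function.** Let $W^\Pi(t)$ be the weight of the jobs, released or not, that policy $\Pi$ has not finished by time $t$. Then
$$\mathrm{cost}(\Pi)=\mathbb E\sum_jw_jC_j=\int_0^\infty\mathbb E\,W^\Pi(t)\,dt .$$

**The optimal policy.** We denote the infimum of $\mathrm{cost}(\Pi)$ by $\mathit{OPT}$. In the complete graph on the jobs, we give the vertices and edges the values
$$D(j)=w_j(r_j+P_j),\qquad D(j,j')=\tfrac1m\min\{w_jP_{j'},\,w_{j'}P_j\}.$$

**Lemma 1.** *Both $\mathbb E\sum_jD(j)$ and $\mathbb E\sum_{j<j'}D(j,j')$ are at most $\mathit{OPT}$.*

*Proof.* Every schedule has $C_j\ge r_j+P_j$ and $C_j\ge\frac1m\sum_{j':\,C_{j'}\le C_j}P_{j'}$. Multiply by $w_j$ and sum over $j$. ∎

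**Approximation ratio.** A policy has ratio at most $\rho$ if its cost is at most $\rho\cdot\mathit{OPT}$ on every instance. Its running time is the worst-case total time needed to compute its decisions in one run.

**Simulation.** Our policy simulates other policies, each with its own clock and service counters. When a simulated policy runs a job, we run that job if it is still unfinished, and otherwise leave the machine idle. If the counters start no higher than the real service, they remain so. Thus we learn of every simulated completion in time, and a job that is finished in the simulation is really finished.

**Quanta and charges.** Fix a *cap* $\sigma\in(0,\infty]$ and a job $j$. Take the points $(A_j(y),w_jF_j(y))$, where $y$ is $0$ or a support point that is at most $\sigma$. Let $0=z_0<\dots<z_l$ be the values of $y$ at the vertices of their upper concave hull.

The service from $z_{i-1}$ to $z_i$ is a *quantum*, and its *index* is the slope of the corresponding hull segment. The indices of a job are positive and decreasing. We order the quanta of all jobs by decreasing index, breaking ties by job number.

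Let $\gamma_j(x)$ be the index of that quantum for $x\in[z_{i-1},z_i)$, and let $\gamma_j(x)=0$ for $x\ge z_l$. The *charge* for service $x$ is $\Gamma_j(x)=\int_0^x\gamma_j$. Put
$$H_j(y)=\mathbb E\,\Gamma_j(\min\{P_j,y\})=\int_0^y\gamma_j(x)(1-F_j(x))\,dx .$$

**Lemma 2.** *We have $H_j\le w_j$, and $H_j(y)\ge w_jF_j(y)$ for $y\le\sigma$, with equality at every $z_i$. Moreover, $\mathbb E\,\Gamma_j(P_j)^2\le2w_j^2$.*

*Proof.* For $y\le z_l$, the value $H_j(y)$ is the height of the hull at $A_j(y)$, and $H_j$ is constant afterwards. Since $F_j$ is constant between support points, the first claims follow. Finally,
$$\mathbb E\,\Gamma_j(P_j)^2=2\int_0^{z_l}\gamma_j(x)\bigl(H_j(z_l)-H_j(x)\bigr)dx\le2w_j\int_0^{z_l}\gamma_j(x)(1-F_j(x))\,dx\le2w_j^2 .\qquad∎$$

For $\lambda>0$, the *$\lambda$-work* of $j$ is the part of $[0,P_j)$ on which $\gamma_j>\lambda$. It is an initial segment, whose length we denote by $S_j(\lambda)$. For $x\le P_j$,
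$$\Gamma_j(x)=\int_0^\infty\min\{x,S_j(\lambda)\}\,d\lambda,\qquad\text{and}\qquad\lambda S_j(\lambda)\le\Gamma_j(P_j).\tag{2}$$

## 3 Arbitrary Release Dates

Let $1/\varepsilon\ge4$ be an integer. The following parameters depend only on $\varepsilon$.

| Parameter | Role |
|---|---|
| $K=2^{1/\varepsilon^2}$ | number of rounds in a phase |
| $h=\varepsilon/4$ | precision within a round |
| $m_0=8K^2/h^3$ | boundary between few and many machines |
| $N$, fixed in (6) | bound on the number of heavy jobs |

### 3.1 Policy RESTART

We scale the given instance so that $w_j\le1\le P_j$ for all $j$. The policy has two components.

The first is the policy PROBE. It cuts the service of job $j$ at the levels $w_j2^i$, $i=0,1,\dots$, and gives rank $i$ to the piece that ends at $w_j2^i$. It always runs up to $m$ released unfinished jobs whose current pieces have the smallest ranks, breaking ties by job number.

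To estimate the weight that PROBE leaves unfinished, define
$$Z_j=\frac{D(j)}{w_j}+\sum_{j'\ne j}\frac{2D(j,j')}{w_j}.$$
Let $Z_j^t$ be obtained by rounding each of these $n$ summands up to a multiple of $t/(2n)$, and put $B(t)=\sum_jw_j\Pr[Z_j^t>t]$.

The second component handles a bounded horizon. Call $[k-1,k)$ *slot $k$*, and call job $j$ *available* in slot $k$ if $r_j<k$. The next lemma makes no assumption on scaling.

**Lemma 3.** *For every instance of total weight $W$, there is a deterministic procedure ROUNDS, with running time $f(\varepsilon)$ times a polynomial, that works in $K$ rounds of length $1+\varepsilon$. In round $k$ it runs only jobs available in slot $k$. The weight $U_k$ left unfinished after round $k$ satisfies, for every policy $\Pi$,*
$$\sum_{k=1}^K\mathbb E\,U_k\le W+\sum_{k=1}^K\mathbb E\,W^\Pi(k).$$

**Policy RESTART.**

1. Choose $s\in\{0,\dots,\varepsilon^{-2}-1\}$ so that the times $t_b=2^{-s}K^b$ minimize $\sum_{b\ge0}t_bB(\varepsilon t_b)$. Wait until time $t_0$.
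2. For phases $b=0,1,\dots$, until all jobs are finished:
   - (a) Simulate the first $\varepsilon t_b$ time units of PROBE from scratch. Let $J_b$ be the set of jobs unfinished in this simulation, $W_b$ their weight, and $\bar x_j$ their simulated service.
   - (b) Form the *residual instance* on $J_b$. Job $j$ keeps its weight and release date. Its processing time is $P_j-\bar x_j$, conditioned on $P_j>\bar x_j$.
   - (c) Simulate ROUNDS on the residual instance, with $t_b$ as the unit of time.

### 3.2 Upper bound on the approximation ratio of RESTART

**Intuitive overview of analysis.** Phase $b$ competes with the cost that an optimal policy incurs between $t_b$ and $t_{b+1}$. That cost may be zero, so a comparison phase by phase fails. However, the restart and the error in Lemma 3 together cost only $O(t_bW_b)$.

A job belongs to $J_b$ only if its vertex and its incident edges have total value at least $\varepsilon w_jt_b/2$. A large loss therefore forces large terms in the graph. Many phases may charge the same job, but their charges form a geometric series, and the choice of $s$ makes the total small.

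For Lemma 3 we distinguish two cases. With many machines, the load is concentrated, so each job can follow its own plan. With few machines, we control a constant number of heavy jobs by dynamic programming and treat the others as a deterministic fluid.

**Formal analysis.**

**Theorem 4.** *RESTART is a deterministic policy for $P\mid r_j,\mathrm{pmtn}\mid\mathbb E[\sum w_jC_j]$ with approximation ratio at most $(1+3\varepsilon)(1+100\varepsilon)$. Its running time is $f(\varepsilon)$ times a polynomial in the input size.*

We first prove the charging bound, then derive the theorem from Lemma 3, and finally prove Lemma 3.

**Lemma 5.** *Step 1 takes time $f(\varepsilon)$ times a polynomial, and $\sum_bt_b\,\mathbb E\,W_b\le20\varepsilon\cdot\mathit{OPT}$.*

*Proof.* Suppose that PROBE completes $j$ in its piece of rank $i$. Then $2^i\le2P_j/w_j$. While $j$ is released and waiting, all machines run pieces of rank at most $i$. Another job $j'$ has at most $\min\{P_{j'},2w_{j'}P_j/w_j\}$ work in such pieces. Hence PROBE completes $j$ by time $Z_j$. As $Z_j\le Z_j^t\le Z_j+t/2$, we get
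$$\mathbb E\,W^{\mathrm{PROBE}}(t)\le B(t)\le\sum_jw_j\Pr[Z_j>t/2].$$

The sum $\sum_jw_jZ_j$ counts every vertex once and every edge four times. By Lemma 1,
$$\sum_{i\in\mathbb Z}2^iB(\varepsilon2^i)\le\sum_jw_j\,\mathbb E\sum_{i:\,2^i<2Z_j/\varepsilon}2^i\le\frac4\varepsilon\,\mathbb E\sum_jw_jZ_j\le\frac{20}\varepsilon\,\mathit{OPT}.$$
The $\varepsilon^{-2}$ choices of $s$ use disjoint sets of powers of two, so the best choice gives at most $20\varepsilon\cdot\mathit{OPT}$.

Given $P_j$, the summands of $Z_j^t$ are independent multiples of $t/(2n)$. We can therefore compute $\Pr[Z_j^t>t]$ exactly by convolution, merging all values above $t$. Only polynomially many of the terms $B(\varepsilon t_b)$ are nonzero. ∎

*Proof of Theorem 4.* Let $\tau_b$ be the real time at which step (c) of phase $b$ starts. Then $\tau_0=(1+\varepsilon)t_0$ and $\tau_{b+1}=\tau_b+(1+2\varepsilon)t_{b+1}$. Since $1+3\varepsilon\le\varepsilon K$, induction gives
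$$t_b\le\tau_b\le(1+3\varepsilon)t_b .$$
Thus round $k$ of phase $b$ starts no earlier than $kt_b$ and ends by $(1+3\varepsilon)(k+1)t_b$. In particular, step (c) respects release dates. So does step (a), whose clock is behind real time.

Let $u_j(b,k)$ indicate that $j$ is unfinished after round $k$ of phase $b$, and put
$$\tilde C_j=t_0+\sum_bt_b\sum_{k=2}^Ku_j(b,k).$$
If $j$ completes in step (a) of phase $b$, then $\tilde C_j=t_b$ and $C_j\le(1+3\varepsilon)\tilde C_j$. If $j$ completes in round $k$ of phase $b$, then $j\in J_b$ and $\tilde C_j\ge(k-1)t_b$, so $C_j\le(1+3\varepsilon)(\tilde C_j+2t_b)$. Also, $J_0$ contains all jobs, because $\varepsilon t_0<1$. With $U_{b,k}=\sum_jw_ju_j(b,k)$, we obtain
$$\sum_jw_jC_j\le(1+3\varepsilon)\Bigl(3\sum_bt_bW_b+\sum_bt_b\sum_{k=2}^KU_{b,k}\Bigr).\tag{3}$$

Fix a policy $\Pi$ and a phase $b$, and condition only on the simulated history of PROBE in this phase. As PROBE is deterministic, this event fixes $P_j$ for $j\notin J_b$ and says exactly that $P_j>\bar x_j$ for $j\in J_b$. The residual processing times are therefore independent and distributed as in step (b).

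Simulating $\Pi$ from scratch gives a policy for the residual instance. Its unfinished weight at time $t$ is at most $\min\{W_b,W^\Pi(t)\}$. Apply Lemma 3 to this policy, bound its term for $k=1$ by $W_b$, and remove the conditioning. As $W^\Pi$ is nonincreasing,
$$t_b\sum_{k=2}^K\mathbb E\,U_{b,k}\le2t_b\,\mathbb E\,W_b+t_b\sum_{k=2}^K\mathbb E\,W^\Pi(kt_b)\le2t_b\,\mathbb E\,W_b+\int_{t_b}^{t_{b+1}}\mathbb E\,W^\Pi(t)\,dt .$$
By (3), the cost of RESTART is at most $(1+3\varepsilon)\bigl(\mathrm{cost}(\Pi)+5\sum_bt_b\,\mathbb E\,W_b\bigr)$. Lemma 5 now gives the ratio.

All jobs are finished once $\varepsilon t_b\ge\max_jr_j+\sum_jP_j$, so there are polynomially many phases. PROBE has polynomially many events, at rational times of polynomial encoding length. This gives the running time. ∎

#### Proof of Lemma 3 for $m\ge m_0$

Divide every slot into $1/h$ *frames* of length $h$. A *plan* for job $j$ is a sequence of service targets $0=y_{j,0}\le y_{j,1}\le\dots\le y_{j,K/h}$. Its increments are at most $h$, and they are zero in the slots in which $j$ is not available. A *grid plan* takes all its values in
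$$Y_j=(\{0\}\cup\operatorname{supp}P_j)+h\mathbb Z .$$
We look for a distribution over grid plans for each job that solves
$$
\begin{aligned}
\text{minimize}\quad&\sum_{k=1}^K\sum_jw_j\,\mathbb E\bigl[1-F_j(y_{j,k/h})\bigr]\\
\text{subject to}\quad&\sum_j\mathbb E\bigl[A_j(y_{j,i})-A_j(y_{j,i-1})\bigr]\le mh\qquad(i=1,\dots,K/h).
\end{aligned}\tag{4}
$$

**Lemma 6.** *The value of (4) is at most $\sum_k\mathbb E\,W^\Pi(k)$ for every policy $\Pi$.*

*Proof.* By (1), the random plans $y_{j,i}=y_j(ih)$ satisfy the constraints and have exactly this objective value. It remains to move them to the grid.

Draw $\xi$ uniformly from $(0,1)$. If $y^-\le y<y^+$ for consecutive points $y^-,y^+$ of $Y_j$, map $y$ to $y^+$ when $y-y^->\xi(y^+-y^-)$, and to $y^-$ otherwise. This map is nondecreasing, fixes $0$, and commutes with adding $h$. It therefore maps plans to grid plans. It preserves $A_j(y)$ in expectation, because $A_j$ is linear on $[y^-,y^+]$. It does not decrease $F_j(y)$, because $F_j(y^-)=F_j(y)$. ∎

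The grid plans of $j$ are the paths in a layered graph with nodes $(i,y)$, where $y\in Y_j\cap[0,K]$. Thus (4) is a linear program with one unit flow per job and $K/h$ further constraints. We compute an optimal vertex. It lies in a face of dimension at most $K/h$ of the product of the flow polytopes, so all but at most $K/h$ jobs use a single path.

Give each exceptional job the plan that has increment $h$ whenever the job is available. This does not increase the objective, and now every job has one deterministic plan. The actual work of frame $i$ is
$$V_i=\sum_j\bigl(\min\{P_j,y_{j,i}\}-\min\{P_j,y_{j,i-1}\}\bigr).$$
Its terms are independent and lie in $[0,h]$. Since $m\ge m_0$, we have $\mathbb E\,V_i\le mh+K\le mh(1+h/2)$ and $\operatorname{Var}V_i\le h\,\mathbb E\,V_i\le2mh^2$. Chebyshev's inequality gives
$$\Pr[V_i>mh(1+h)\text{ for some }i]\le\frac Kh\cdot\frac8{mh^2}\le\frac1K .$$
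This event contributes at most $W$ to $\sum_k\mathbb E\,U_k$. Suppose that it does not occur.

In round $k$, ROUNDS considers the unfinished jobs that have not reached $y_{j,k/h}$. It runs up to $m$ of them, preferring those whose current work belongs to the earliest frame. Assume inductively that the earlier rounds met their targets. Number the frames of slot $k$ from $1$, and let $f_i$ be the time within the round at which the work of the first $i$ frames is done, with $f_0=0$.

While at least $m$ jobs have such work left, all machines perform it. This period ends by time $ih(1+h)$, and afterwards every job with such work runs continuously. Hence
$$f_i\le\max\{ih(1+h),f_{i-1}\}+h,$$
and by induction $f_i\le ih(1+h)+h$. All targets of the round are met by time $1+2h\le1+\varepsilon$.

Consequently $\sum_k\mathbb E\,U_k$ is at most $W$ plus the value of (4). Lemma 6 completes this case. ∎

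#### Proof of Lemma 3 for $m<m_0$

Scale the weights so that $W=1$. We count finished rather than unfinished weight. A job is *heavy* if $w_j>1/N$, and *light* otherwise. There are fewer than $N$ heavy jobs. For the light jobs, we use the quanta with cap $\sigma=h$. By Lemma 2,
$$\sum_{j\text{ light}}\mathbb E\,\Gamma_j(P_j)\le1,\qquad\sum_{j\text{ light}}\mathbb E\,\Gamma_j(P_j)^2\le\frac2N.\tag{5}$$

For $a\in[h,2m]^K$, define the *sequential process*. It has a single server that can do $a_k$ units of work in slot $k$. Among the current quanta of the available unfinished light jobs, it always serves the first one in our order. It idles if there is none.

Let $R_k(\lambda)$ be the total $\lambda$-work of the light jobs available in slot $k$, with $R_0=0$. The process gives priority to $\lambda$-work. The amount $G_k(\lambda)$ of $\lambda$-work done by the end of slot $k$ thus satisfies $G_0=0$ and
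$$G_k=\min\{G_{k-1}+a_k,\,R_k\}=\min_{0\le i\le k}\{R_i+a_{i+1}+\dots+a_k\}.$$
By (2), the total charge at that time is $\Phi_k(a)=\int_0^\infty G_k(\lambda)\,d\lambda$. Any schedule that does at most $a_i$ light work in each slot $i$ satisfies the recursion with "$\le$". Its total light charge at time $k$ is therefore at most $\Phi_k(a)$.

Define $\phi_k(a)$ like $\Phi_k(a)$, but with every $R_i(\lambda)$ replaced by $\mathbb E\,R_i(\lambda)$. These expectations are step functions of $\lambda$ with polynomially many steps, so $\phi_k(a)$ can be computed exactly.

**Lemma 7.** *The random variable $\Delta=\sup_{k,a}|\Phi_k(a)-\phi_k(a)|$ satisfies*
$$\mathbb E\,\Delta\le\delta:=\frac{2m_0K+4/h}N+K(1+2\ln N)\sqrt{2/N}.$$

*Proof.* We split the integrals into three ranges. All bounds are uniform in $k$ and $a$.

- For $\lambda<1/N$, both integrands lie in $[0,2mK]$. This range contributes at most $2m_0K/N$.
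- For $1/N\le\lambda\le N$, the integrands differ by at most $\sum_{i=1}^K|R_i-\mathbb E\,R_i|$. By (2) and (5), $\operatorname{Var}R_i(\lambda)\le2/(N\lambda^2)$. The expected contribution is at most $2K\sqrt{2/N}\ln N$.
- For $\lambda>N$, put $X=\sum_{j\text{ light}}\Gamma_j(P_j)$, so that $\mathbb E\,X^2\le3$. As $G_k\ge\min\{R_k,h\}$, we have $0\le R_k-G_k\le R_k^2/h\le X^2/(h\lambda^2)$. The corresponding difference for $\phi_k$ is at most $1/(h\lambda^2)$. Replacing the integrands by $R_k$ and $\mathbb E\,R_k$ thus costs at most $4/(hN)$ in expectation. Finally, $\int_N^\infty R_k\,d\lambda$ is a sum of independent terms in $[0,\Gamma_j(P_j)]$, so its variance is at most $2/N$. Summing its expected deviation over $k$ gives at most $K\sqrt{2/N}$. ∎

We choose the integer $N$, depending only on $\varepsilon$, so large that
$$K\Bigl(2\delta+\frac{m_0K}{hN}+\frac KN\Bigr)\le1.\tag{6}$$

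Put $g=h/N$, and divide the first $1+2h$ time units of every round into *ticks* of length $g^2$. In each tick, a *strategy* reserves one machine each for at most $m$ available heavy jobs. It may use random bits and its observations of the heavy jobs, but it does not observe the light jobs. Define
$$a_k=m(1+3h)-(\text{machine time reserved in round }k)\in[h,2m].$$
The *value* of the strategy is
$$\mathbb E\sum_{k=1}^K\bigl(\text{heavy weight finished by the end of round }k+\phi_k(a)\bigr).$$

Take as the state the current tick, the set of finished heavy jobs, and the number of ticks reserved for each heavy job in each round so far. By independence, this defines a Markov decision process. Its numbers of states and actions are bounded in terms of $\varepsilon$. Backward induction finds a deterministic strategy whose value $v^*$ is maximum among all strategies.

ROUNDS follows this strategy. It gives the unreserved machines to the available unfinished light jobs whose current quanta come first. A light job that has exhausted its quanta is not run.

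**Lemma 8.** *For every policy $\Pi$,*
$$\sum_k(1-\mathbb E\,W^\Pi(k))-K\Bigl(\delta+\frac{m_0K}{hN}\Bigr)\ \le\ v^*\ \le\ \sum_k(1-\mathbb E\,U_k)+K\Bigl(\delta+\frac KN\Bigr).$$

*Proof.* **First inequality.** We construct a strategy. It draws its own sample of the light processing times and follows $\Pi$ on the real heavy jobs and the sampled light jobs. This run is distributed like a real run of $\Pi$.

Cut each slot of this run into *steps* of length $g$. We maintain the following invariant: before each step, every available heavy job is either finished or at least $g$ ahead of its service under $\Pi$. To establish it for newly available jobs, each round opens by reserving time $g$ for every available heavy job. This takes time at most $Ng=h$.

By the invariant, we already know every completion that $\Pi$ can observe in the next step. We can therefore determine how much service it gives to each heavy job in that step. Round these amounts up to multiples of $g^2$. Each remains at most $g$, and their sum grows by at most $Ng^2=gh$. Fill the machines one after another with these amounts, wrapping around at time $g(1+h)$ (McNaughton's rule [10]). This yields a feasible reservation in whole ticks and preserves the invariant.

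The reservations of a round end by time $h+(1+h)$. They exceed the heavy work of $\Pi$ in the slot by at most $2h$, so $a_k$ is at least the light work of $\Pi$ in slot $k$. Every heavy job that $\Pi$ finishes by time $k$ is finished after round $k$.

By time $k$, policy $\Pi$ finishes at most $mK/h$ light jobs with $P_j>h$. Their weight is at most $m_0K/(hN)$. By (1) and Lemma 2, the expected weight of the other light jobs that it finishes is
$$\sum_{j\text{ light}}w_j\,\mathbb E\,F_j(\min\{y_j(k),h\})\le\sum_{j\text{ light}}\mathbb E\,H_j(y_j(k))=\mathbb E\sum_{j\text{ light}}\Gamma_j(x_j(k))\le\mathbb E\,\Phi_k(a).$$
Although $a$ depends on the sample, Lemma 7 is uniform in $a$ and bounds the last term by $\mathbb E\,\phi_k(a)+\delta$. Summing over $k$ proves the first inequality.

**Second inequality.** Under ROUNDS, the vector $a$ is independent of the light jobs, so we may fix it. We claim that by the end of round $k$, ROUNDS has done all the work that the sequential process does by the end of slot $k$.

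Assume this for $k-1$, and call the outstanding work of slot $k$ *due*. Let $j$ have due work in its current quantum $Q$. Let $j'$ be an available unfinished light job with current quantum $Q'$ and no due work. When the sequential process served $Q$ in slot $k$, job $j'$ was in $Q'$ or in an earlier quantum. Hence $Q$ precedes $Q'$, and ROUNDS gives priority to due work.

Suppose that some job $j$ still has due work at the end of the round. Whenever an unreserved machine was not doing due work, $j$ was running, and $j$ runs for at most $h$ time units. The unreserved machine time is $a_k+mh$. So at least $a_k$ units of due work were done. Since there were at most $a_k$ units, this is a contradiction, and the claim follows.

Now apply (1) to the sequential process at the end of slot $k$. The expected charge of $j$ exceeds its expected finished weight by $\mathbb E[H_j(y_j)-w_jF_j(y_j)]$. By Lemma 2, the expression inside vanishes at the endpoints of quanta, and is otherwise at most $w_j(1-F_j(y_j))$. The excess is thus at most $w_j$ times the probability that $j$ is unfinished and strictly inside a quantum.

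The sequential process interrupts a quantum only at the end of a slot, so there are at most $K$ such jobs. Its expected finished weight is therefore at least
$$\mathbb E\,\Phi_k(a)-K/N\ge\phi_k(a)-\delta-K/N .$$
By the claim, the same bound holds for the light jobs under ROUNDS. Add the heavy jobs, sum over $k$ and average over $a$. ∎

Lemma 8 and (6) prove Lemma 3 for $m<m_0$. This completes the proof of Theorem 4.

### 3.3 Lower bound on the running time

The deterministic special case $1\mid r_j,\mathrm{pmtn}\mid\sum w_jC_j$ is strongly NP-hard [8]. For polynomially bounded integer data, its optimum is a polynomially bounded integer. Hence, unless P = NP, the function $f$ in Theorem 4 cannot be polynomial in $1/\varepsilon$.

## 4 Uniform Release Dates

We now assume that $r_j=0$ for all jobs, and use the quanta with cap $\sigma=\infty$. The *Gittins index policy* always runs up to $m$ unfinished jobs whose current quanta come first. The current quantum of a job only moves later in the order, so a running quantum is never interrupted.

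For deterministic jobs, this is list scheduling by weight-to-size ratio. Its approximation ratio is therefore at least $(1+\sqrt2)/2\approx1.207$ [7]. We prove the following upper bound.

**Theorem 9.** *The Gittins index policy has approximation ratio at most $4/3$ for $P\mid\mathrm{pmtn}\mid\mathbb E[\sum w_jC_j]$.*

*Proof.* Consider any policy $\Pi$ of finite cost, and let $T_j(x)=\min\{t:y_j(t)\ge x\}$. By (1), $C_j=T_j(P_j)$, and $T_j$ is independent of $P_j$. The expected waiting time $\omega_j(x)=\mathbb E\,T_j(x)-x$ is nondecreasing.

The measures $dH_j$ and $w_j\,dF_j$ have the same total mass, and $H_j\ge w_jF_j$. Hence $w_j\int\psi\,dF_j\ge\int\psi\,dH_j$ for every nondecreasing function $\psi$. Equality holds if $\psi$ is constant on every $(z_{i-1},z_i]$.

Taking $\psi(x)=x$ shows that $\kappa_j:=w_j\mathbb E\,P_j-\int x\,dH_j$ is nonnegative. Taking $\psi=\omega_j$ gives
$$w_j\,\mathbb E\,C_j\ge\kappa_j+\mathbb E\int_0^{P_j}\gamma_j(x)T_j(x)\,dx .$$
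Let $M^\Pi(\lambda)=\sum_j\int_0^{S_j(\lambda)}T_j(x)\,dx$. This is the integral over time of the remaining $\lambda$-work. Summing over the jobs, we get
$$\mathrm{cost}(\Pi)\ge\sum_j\kappa_j+\mathbb E\int_0^\infty M^\Pi(\lambda)\,d\lambda .$$
Equality holds for the Gittins index policy, since it never interrupts a quantum. It thus suffices to show, for every realization and every $\lambda$, that its value $M$ is at most $\frac43M^\Pi$.

Let $\tau$ be the first time at which fewer than $m$ jobs have $\lambda$-work left under the Gittins index policy. Let $e_j$ be the $\lambda$-work of $j$ that remains at that time. Before $\tau$, all machines do $\lambda$-work. After $\tau$, every job with $\lambda$-work runs continuously. Therefore
$$M=\frac{m\tau^2}2+\sum_j\Bigl(\tau e_j+\frac{e_j^2}2\Bigr).$$
The term $\tau e_j$ is the delay that the early work causes for the late work of $j$. It plays the role of a red arc in [5], since $\Pi$ can avoid it by starting $j$ at once. We group it with the other two kinds of terms.

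Under $\Pi$, the remaining $\lambda$-work at time $t$ is at least $m\tau+\sum_je_j-mt$. It is also at least $\sum_j(e_j-t)_+$. Integrate the first bound up to $u=3\tau/2$ and the second from $u$ onwards. This gives
$$\frac43M^\Pi\ge\frac{m\tau^2}2+\sum_j\Bigl(2\tau e_j+\frac23(e_j-u)_+^2\Bigr).$$
If $e_j\le u$, the term of $j$ is $2\tau e_j\ge\tau e_j+e_j^2/2$. If $e_j>u$, it equals
$$\frac23e_j^2+\frac32\tau^2=\tau e_j+\frac{e_j^2}2+\frac{(e_j-3\tau)^2}6 .$$
Hence $M\le\frac43M^\Pi$. ∎

## 5 Conclusion

Preemptive stochastic scheduling on identical machines admits an approximation scheme, just as its deterministic counterpart does. Without release dates, the much simpler Gittins index policy is already within a factor of $4/3$ of the optimum.

Several questions remain. Our function $f(\varepsilon)$ is far too large for practical use. RESTART needs all release dates and distributions in advance, so it does not improve the online guarantee of [11]. The exact ratio of the Gittins index policy lies between $1.207$ and $4/3$. Finally, one may ask whether the scheme extends to jobs with several operations, such as a test that reveals the length of the processing part.
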